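\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{thmE}{Theorem E}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{convention*}{Convention}

\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Bir}{\mathrm{Bir}}

\title{\textbf{On the linear isoperimetry of Higman's group}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
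\maketitle

\begin{abstract}
We prove that Higman's group satisfies an analogue of Kazhdan's property (T) for arbitrary linear representations over arbitrary fields. In a representation without non-zero invariant vectors, the standard generators increase the dimension of every finite-dimensional subspace by a uniform factor. It follows that the group has no non-trivial amenable quotient, and that all its Schreier graphs with more than one vertex are uniformly non-amenable. We also deduce that it has no non-trivial birational action on any algebraic variety, whatever the dimension and the characteristic. The proof yields a general obstruction to amenability: an amenable group contains no cycle of elements of infinite order in which each element conjugates the next one to a proper power.
\end{abstract}

\medskip

For $d\geq 4$, consider the group
$$H_d:=\langle a_i,\ i\in\bbZ/d\bbZ \mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2,\ i\in\bbZ/d\bbZ\rangle .$$
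Higman proved that $H:=H_4$ is infinite and has no non-trivial finite quotient, and obtained from it the first finitely generated infinite simple groups \cite{Higman}.

In most other respects, $H$ is a flexible group. It is SQ-universal \cite{Schupp} and acylindrically hyperbolic \cite{MinasyanOsin}. It acts on a CAT(0) square complex with solvable stabilisers, so by \cite{NibloReeves} it has no infinite subgroup with property (T). Martin made a systematic study of this complex \cite{Martin}. He observed that the distortion of the edge groups orients the boundary of every square, and he proved that every non-trivial endomorphism of $H$ is an automorphism. He also showed that a subgroup of $H$ is either solvable or contains a non-abelian free group, which determines the amenable subgroups of $H$. Building on this geometry, Horbez--Huang proved that $H_d$ is superrigid for measure equivalence when $d\geq 5$ \cite{HorbezHuang}.

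Much of the interest in $H$ comes from asking what remains of Higman's theorem when finite sets are replaced by approximations. One can consider approximate actions on finite sets. This leads to soficity and related notions, which were studied for $H$ in \cite{Thom,HelfgottJuschenko,KKR}. One can also consider genuine actions, on sets or on vector spaces, with a finite part that is almost invariant. This leads to amenability. The absence of finite quotients does not exclude such actions: there are finitely generated infinite simple amenable groups \cite{JuschenkoMonod}, and a finitely presented one was recently announced \cite{OpenAI}. To our knowledge, it was not known whether $H$ has a non-trivial amenable quotient.

In this article we settle the second form of the question, for all sets and all vector spaces at once.\\

Let $V$ be a linear representation of $H_d$ over a field, and let $W\subset V$ be a finite-dimensional subspace. We write $W^{H_d}$ for the space of invariant vectors lying in $W$, and we set
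$$\partial W:=\dim\Big(W+\sum_i a_iW\Big)-\dim W .$$

\begin{thmA}
For every $d\geq 4$ there is a constant $C_d$ with the following property. For every field $k$, every linear representation $V$ of $H_d$ over $k$ and every finite-dimensional subspace $W\subset V$, we have
$$\dim W-\dim W^{H_d}\leq C_d\cdot\partial W .$$
For Higman's group $H=H_4$, one can take $C_4=10^6$.
\end{thmA}

When $\partial W=0$, this says that $H_d$ has no non-trivial finite-dimensional representation, which is equivalent to Higman's theorem. In general, it says that an almost invariant subspace consists almost entirely of invariant vectors.

Isoperimetric inequalities for subspaces were studied by Elek \cite{Elek}, Bartholdi \cite{Bartholdi} and Gromov \cite{Gromov}. The closest precedent for Theorem A is due to Lubotzky--Zelmanov, who showed that property (T) forces the expansion of subspaces in irreducible finite-dimensional unitary representations \cite{LubotzkyZelmanov}. Their argument replaces a subspace by its orthogonal projection, so it needs an invariant inner product. We know of no earlier example of an infinite group, with or without property (T), that satisfies the inequality of Theorem A in all its representations. As the inequality passes to quotients and $H$ is SQ-universal, every countable group embeds in a group that satisfies it. The field has to be commutative: Fisher--Gardam--S\'anchez-Peralta embed the group algebras of $H$ in division rings \cite{FGS}, so $H$ has a faithful representation of dimension one over a division ring.

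Applying Theorem A to permutation representations gives the following.

\begin{thmB}
Let $H_d$ act on a set $\Omega$, and let $\Omega_0$ be the set of global fixed points. Then every finite subset $\Phi\subset\Omega$ satisfies
$$|\Phi\setminus\Omega_0|\leq C_d\cdot\Big|\bigcup_i a_i\Phi\setminus\Phi\Big| .$$
In particular, every invariant mean on $\Omega$ gives full mass to $\Omega_0$, and $H_d$ has no non-trivial amenable quotient.
\end{thmB}

Thus all the simple quotients of Higman's group are non-amenable, with a common isoperimetric constant. In the terminology of Glasner--Monod \cite{GlasnerMonod} and Cornulier \cite{CornulierFM}, the group $H$ has properties (F) and FM. The infinite groups with these properties that we know from the literature are built from Kazhdan groups or from lattices in products; see also \cite{BekkaOlivier}.\\

No assumption is made on the action in Theorem B. It therefore applies to transformations that are only partially defined, such as birational maps.

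\begin{thmC}
Let $Y$ be an irreducible algebraic variety over a field. Then every morphism from $H_d$ to the group $\Bir(Y)$ of birational transformations of $Y$ is trivial. In particular, no non-trivial quotient of Higman's group embeds in a Cremona group of any rank.
\end{thmC}

Our deduction uses points over finite fields. This method was used by Cornulier to prove that Cremona groups are sofic \cite{CornulierCremona}, and by Cantat--Xie to prove that Kazhdan groups of birational transformations of complex varieties are residually finite \cite{CantatXie}. Theorem B plays the role that property (T) has in their work.

Two further classes of targets are covered by the same inequalities. A unital algebra $A$ over a field is \emph{amenable} if, for every finite subset $S\subset A$ and every $\varepsilon>0$, there is a non-zero finite-dimensional subspace $F\subset A$ with $\dim(F+\sum_{s\in S}sF)\leq(1+\varepsilon)\dim F$.

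\begin{corD}
Every morphism from $H_d$ to one of the following groups is trivial:
\begin{itemize}
\item the full group of a hyperfinite equivalence relation preserving a probability measure,
\item the group $\GL_n(A)$, where $A$ is either an amenable algebra without zero divisors, or the group algebra of an amenable group over a field.
\end{itemize}
\end{corD}

The exponent $2$ matters only in the last part of the proof of Theorem A. The rest of the argument applies to all the Higman-like groups of \cite{Martin}, many of which do have non-trivial finite quotients. It gives a restriction on the relations that can hold in any amenable group.

\begin{thmE}
Let $d\geq 2$, and let $a_i$, $i\in\bbZ/d\bbZ$, be elements of an amenable group such that $a_ia_{i+1}a_i^{-1}=a_{i+1}^{m_i}$ for some integers $m_i\geq 2$. Then every $a_i$ has finite order.
\end{thmE}

Our results concern genuine actions, and they do not decide whether $H$ is sofic. They also leave open the analogue of Corollary D for the unitary group of the hyperfinite $\mathrm{II}_1$ factor.\\

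The idea of the proof is easiest to see for a finite subset $\Phi$ of $H$. Let $r_g$ be the number of orbits of an element $g$ that meet $\Phi$. If $\Phi$ is viewed as a set of squares in the complex of \cite{Martin}, then $r_{a_i}$ counts the edges of type $i$ of these squares. The relation $aba^{-1}=b^2$ implies that
$$r_{b^{2^L}}\leq r_b+L\cdot r_a\qquad\text{for all } L\geq 1 .$$
If $\Phi$ is well spread along each orbit of $b$ that it meets, then the left-hand side is comparable to $2^Lr_b$, so $r_b$ is much smaller than $r_a$. This cannot hold at all four corners of an oriented square. An almost invariant set need not be well spread, because a few stray points may account for most of the orbits. We therefore remove the sparse parts of $\Phi$ one after another, and show that the total loss is controlled by the boundary of $\Phi$. Each of these steps makes sense for subspaces. What is left at the end is a subspace on which all the generators are locally finite, and we treat it with a quantitative form of Higman's argument on smallest prime divisors.\\

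Section \ref{sec:prelim} fixes the notation and introduces the rank of a subspace, which replaces the number of orbits. In Section \ref{sec:reduction}, we prove the inequality above, describe the removal process and obtain Theorem E. Section \ref{sec:torsion} deals with the remaining subspaces and completes the proof of Theorem A. Theorems B and C and Corollary D are derived in Section \ref{sec:actions}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Higman-like groups}

To an integer $d\geq 2$ and integers $m_i\geq 2$, $i\in\bbZ/d\bbZ$, we associate the \emph{Higman-like group}
$$G:=\langle a_i,\ i\in\bbZ/d\bbZ\mid a_ia_{i+1}a_i^{-1}=a_{i+1}^{m_i},\ i\in\bbZ/d\bbZ\rangle .$$
Let $L$ be the least positive integer such that
\begin{equation}\label{eq:L}
2^L>(d+1)(L+1),
\end{equation}
and set $n_i:=m_{i-1}^L$. Then $n_i\geq 2^L$ and $a_{i-1}^La_ia_{i-1}^{-L}=a_i^{n_i}$. For Higman's group, we have $L=5$ and $n_i=32$.

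\begin{convention*}
Throughout Sections \ref{sec:prelim} to \ref{sec:torsion}, $V$ is a linear representation of $G$ over a field $k$. The letters $U$ and $W$, with or without decorations, denote finite-dimensional subspaces of $V$.
\end{convention*}

\subsection{The rank of a subspace}

For $g\in\GL(V)$ and $n\geq 1$, we set
$$W[g,n]:=W+gW+\cdots+g^{n-1}W,\qquad \partial_gW:=\dim(W+gW)-\dim W .$$
The map $g$ induces a surjection from $W[g,n+1]/W[g,n]$ onto $W[g,n+2]/W[g,n+1]$. Hence the sequence
$$\partial_g\big(W[g,n]\big)=\dim W[g,n+1]-\dim W[g,n],\qquad n\geq 1,$$
is non-increasing. In particular,
\begin{equation}\label{eq:window}
\dim W[g,n]\leq\dim W+(n-1)\,\partial_gW .
\end{equation}

\begin{definition}[rank]
The \emph{rank} $r_g(W)$ is the eventual value of the sequence $\partial_g(W[g,n])$. Equivalently, $r_g(W)=\lim_n\frac1n\dim W[g,n]$.
\end{definition}

Let the polynomial ring $k[t]$ act on $V$ through $t\mapsto g$. The submodule $k[g]W$ generated by $W$ is the direct sum of a free module and of a module of finite dimension over $k$, and $r_g(W)$ is the rank of the free part. In particular, $r_g(W)=0$ if and only if $k[g]W$ is finite-dimensional. It is clear from the definition that, for $h\in\GL(V)$,
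\begin{equation}\label{eq:conj}
r_{hgh^{-1}}(W)=r_g(h^{-1}W).
\end{equation}

\begin{lem}\label{lem:monotone}
Let $W\subset U$, $g\in\GL(V)$ and $n\geq 1$. Then
$$0\leq r_g(U)-r_g(W)\leq r_{g^n}(U)-r_{g^n}(W)\leq\dim U-\dim W .$$
\end{lem}

\begin{proof}
It is enough to treat the case $U=W+kv$ with $v\notin W$. The rank $r_g$ increases by $0$ if $P(g)v\in k[g]W$ for some non-zero polynomial $P$, and by $1$ otherwise. The same holds for $r_{g^n}$. If $r_{g^n}$ does not increase, then $P(g^n)v\in k[g^n]W\subset k[g]W$ for some non-zero $P$, so $r_g$ does not increase either.
\end{proof}

\section{Reduction to torsion subspaces}\label{sec:reduction}

We say that $W$ is a \emph{torsion subspace} if $r_{a_i}(W)=0$ for every $i$. The aim of this section is to show that an almost invariant subspace contains a torsion subspace of small codimension. Theorem E will follow.

\subsection{The inequality given by a Baumslag--Solitar relation}

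\begin{prop}\label{prop:rank}
Let $a,b\in\GL(V)$ satisfy $aba^{-1}=b^m$ with $m\geq 2$, and let $n=m^L$. Then, for every $W$,
$$r_{b^n}(W)\leq r_b(W)+L\cdot r_a(W).$$
\end{prop}

\begin{proof}
Let $U=W[a,j]$, where $j$ is so large that $\partial_aU=r_a(W)$. By \eqref{eq:window},
$$\dim(U+a^{-L}U)=\dim(U+a^LU)\leq\dim U[a,L+1]\leq\dim U+L\cdot r_a(W).$$
Since $b^n=a^Lba^{-L}$, equation \eqref{eq:conj} and Lemma \ref{lem:monotone} give
$$r_{b^n}(U)=r_b(a^{-L}U)\leq r_b(U+a^{-L}U)\leq r_b(U)+L\cdot r_a(W).$$
Finally, as $W\subset U$, Lemma \ref{lem:monotone} gives $r_{b^n}(W)-r_b(W)\leq r_{b^n}(U)-r_b(U)$.
\end{proof}

We now use that the relations of $G$ form a cycle. Summing over them gives the following.

\begin{cor}\label{cor:cycle}
For every $W$, we have $\sum_i r_{a_i^{n_i}}(W)\leq(L+1)\sum_i r_{a_i}(W)$.\qed
\end{cor}

\subsection{Removing sparse parts}

We measure the failure of invariance as follows.

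\begin{definition}[defect and reductions]
The \emph{defect} of $W$ is
$$\delta(W):=\sum_i\big(\dim W[a_i,n_i]-\dim W\big).$$
A \emph{reduction} of $W$ is a proper subspace $W'\subsetneq W$ such that, for some $i$,
$$\dim W[a_i,n_i]-\dim W'[a_i,n_i]\geq(d+1)(\dim W-\dim W').$$
\end{definition}

By \eqref{eq:window}, and since $n_i\geq 2$, we have
\begin{equation}\label{eq:defect}
\sum_i\partial_{a_i}W\ \leq\ \delta(W)\ \leq\ \sum_i(n_i-1)\,\partial_{a_i}W .
\end{equation}

\begin{lem}\label{lem:reduction}
If $W'$ is a reduction of $W$ of codimension $c$, then $\delta(W')\leq\delta(W)-c$.
\end{lem}

\begin{proof}
We have $\delta(W)-\delta(W')=\sum_i\big(\dim W[a_i,n_i]-\dim W'[a_i,n_i]\big)-dc$. All the terms of the sum are non-negative, and one of them is at least $(d+1)c$.
\end{proof}

The next lemma shows that a subspace without reductions is well spread. Its proof, by induction over translates, is modelled on Petridis's proof of the Pl\"unnecke inequalities \cite{Petridis}.

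\begin{lem}\label{lem:spread}
Let $g\in\GL(V)$, $n\geq 1$ and $\kappa>0$. Assume that every subspace $W'\subset W$ satisfies
$$\dim W[g,n]-\dim W'[g,n]\leq\kappa\,(\dim W-\dim W').$$
Then $n\cdot r_g(W)\leq\kappa\cdot r_{g^n}(W)$.
\end{lem}

\begin{proof}
Set $W_0:=0$ and $W_j:=W[g^n,j]$ for $j\geq 1$. We claim that
\begin{equation}\label{eq:spread}
\dim W_j[g,n]\leq\kappa\dim W_j\qquad\text{for all } j\geq 0 .
\end{equation}
This is clear for $j=0$. To pass from $j$ to $j+1$, let $W':=W\cap g^{-nj}W_j$. As $W_{j+1}=W_j+g^{nj}W$, we have
$$\dim W_{j+1}-\dim W_j=\dim W-\dim W' .$$
On the other hand, $W_{j+1}[g,n]=W_j[g,n]+g^{nj}W[g,n]$, and both summands contain $g^{nj}W'[g,n]$. Therefore
$$\dim W_{j+1}[g,n]-\dim W_j[g,n]\leq\dim W[g,n]-\dim W'[g,n]\leq\kappa\,(\dim W_{j+1}-\dim W_j),$$
which proves \eqref{eq:spread}. Now $W_j[g,n]=W[g,nj]$ for $j\geq 1$. Dividing \eqref{eq:spread} by $j$ and letting $j$ tend to infinity gives the result.
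\end{proof}

\begin{prop}\label{prop:torsion}
A subspace that has no reduction is a torsion subspace.
\end{prop}

\begin{proof}
If $W$ has no reduction, then Lemma \ref{lem:spread} applies for every $i$, with $g=a_i$, $n=n_i$ and $\kappa=d+1$. Together with Corollary \ref{cor:cycle}, it gives
$$2^L\sum_ir_{a_i}(W)\leq(d+1)\sum_ir_{a_i^{n_i}}(W)\leq(d+1)(L+1)\sum_ir_{a_i}(W).$$
By \eqref{eq:L}, all the ranks $r_{a_i}(W)$ vanish.
\end{proof}

\begin{cor}\label{cor:torsion}
Every $W$ contains a torsion subspace of codimension at most $\delta(W)$.
\end{cor}

\begin{proof}
Starting from $W$, pass to a reduction as long as there is one. The process ends at a torsion subspace by Proposition \ref{prop:torsion}. Since defects are non-negative, Lemma \ref{lem:reduction} shows that the total codimension is at most $\delta(W)$.
\end{proof}

\begin{proof}[Proof of Theorem E]
Let $Q$ be the amenable group, and suppose that some $a_j$ has infinite order. The Higman-like group $G$ acts on $V=\bbQ[Q]$ by left multiplication. The translates of a non-empty finite subset of $Q$ by the positive powers of $a_j$ have an infinite union, so the only torsion subspace of $V$ is zero. Let $W$ be spanned by a finite subset $\Phi\subset Q$. Corollary \ref{cor:torsion} and \eqref{eq:defect} give
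$$|\Phi|\leq\delta(W)\leq\sum_i(n_i-1)\,|a_i\Phi\setminus\Phi| .$$
As this holds for every $\Phi$, it contradicts F{\o}lner's criterion.
\end{proof}

\section{The structure of torsion subspaces}\label{sec:torsion}

We now complete the proof of Theorem A. We assume from now on that $m_i=2$ for every $i$, so that $G=H_d$ and $n_i=2^L$. Extending the scalars changes none of the dimensions in Theorem A, so we also assume that $k$ is algebraically closed.

\subsection{Periodic subspaces}

\begin{definition}[period and interior]
A subspace $W$ is \emph{periodic} if there is an integer $N\geq 1$ such that every $a_i^N$ fixes $W$ pointwise. The least such integer is the \emph{period} of $W$.

The \emph{interior} of an arbitrary subspace $W$ is $W^\circ:=\{v\in W\mid a_iv\in W\text{ for every } i\}$.
\end{definition}

A subspace of a periodic subspace $W$ is periodic, and its period divides that of $W$. The subspaces of period $1$ are those that consist of invariant vectors.

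\begin{lem}\label{lem:interior}
We have $\dim W-\dim W^\circ\leq\delta(W)$ and $\delta(W^\circ)\leq(d+1)\,\delta(W)$.
\end{lem}

\begin{proof}
The subspace $W\cap a_i^{-1}W$ has codimension $\partial_{a_i}W$ in $W$, so the first inequality follows from \eqref{eq:defect}. Since $W^\circ[a_i,n_i]\subset W[a_i,n_i]$, we have $\delta(W^\circ)\leq\delta(W)+d\,(\dim W-\dim W^\circ)$, which gives the second one.
\end{proof}

We will use the following observation twice.

\begin{lem}\label{lem:order}
Let $b$ be one of the generators $a_i$, and let $M\supset W$ be a subspace of $V$ with $bM=M$. Assume that some $A\in\GL(M)$ fixes $W$ pointwise and satisfies $AbA^{-1}=b^e$ on $M$. Then $b^{e-1}$ fixes $W^\circ$ pointwise.
\end{lem}

\begin{proof}
For $v\in W^\circ$, both $v$ and $bv$ are fixed by $A$. Thus $b^ev=AbA^{-1}v=bv$.
\end{proof}

\begin{prop}\label{prop:periodic}
The interior of a torsion subspace is periodic, with an odd period.
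\end{prop}

\begin{proof}
Let $W$ be a torsion subspace. Fix $i$, and write $a=a_i$ and $b=a_{i+1}$.

We first place $W$ inside a finite-dimensional representation of $\langle a,b\rangle$. Let $T\subset V$ be the space of vectors $v$ such that $k[b]v$ is finite-dimensional. Replacing $b$ by $b^2=aba^{-1}$ does not change $T$, so $aT=T$. As $W\subset T$, the finite-dimensional $a$-invariant space $U:=k[a]W$ is contained in $T$. Hence $M:=k[b]U$ is finite-dimensional and $b$-invariant. It is also $a$-invariant, since $aM=k[b^2]U\subset M$.

On $M$, the operator $b$ is conjugate to its square. Squaring therefore permutes its eigenvalues, which must be roots of unity of odd order. The same argument for the index $i-1$ shows that the eigenvalues of $a$ on $U$ are roots of unity.

We claim that there are $N\geq 1$ and $A\in\GL(M)$ such that $A$ fixes $U$ pointwise and $AbA^{-1}=b^{2^N}$ on $M$. If $k$ has positive characteristic, then unipotent operators have finite order. So $a$ has some finite order $N$ on $U$, and we take $A=a^N$.

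Suppose that $k$ has characteristic zero. Consider the Jordan decompositions $a=a_sa_u$ and $b=b_s\exp(x)$ on $M$, where $x$ is nilpotent. By uniqueness of these decompositions, $ab_sa^{-1}=b_s^2$ and $axa^{-1}=2x$. Since $b_s$ has odd order, there is $j\geq 1$ such that conjugation by $a^j$ fixes $b_s$. It also multiplies $x$ by the scalar $2^j$. The unipotent part of a linear map fixes all its eigenvectors, and the unipotent part of conjugation by $a^j$ is conjugation by $a_u^j$. Thus $a_u^j$ commutes with $b_s$ and $x$, hence with $b$. It follows that $a_s^jba_s^{-j}=b^{2^j}$. The restriction of $a_s$ to $U$ is the semisimple part of the restriction of $a$, so it has finite order. We choose a multiple $N$ of $j$ such that $a_s^N$ is trivial on $U$, and we take $A=a_s^N$. This proves the claim.

By Lemma \ref{lem:order}, the odd power $b^{2^N-1}$ fixes $W^\circ$ pointwise. As $i$ was arbitrary, the result follows.
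\end{proof}

\subsection{The smallest prime divisor of the period}

The first part of the next proposition is Higman's original argument \cite{Higman}. Used alone, it would multiply the defect by a constant for each prime divisor of the period, and the number of these divisors is not bounded. The second part removes all but a bounded number of them at no such cost.

\begin{definition}[exceptional prime]
An odd prime $p$ is \emph{exceptional} if it is the characteristic of $k$, or if the multiplicative order of $2$ modulo $p$ is at most $d$.
\end{definition}

\begin{prop}\label{prop:prime}
Let $W$ be periodic with an odd period $N>1$, and let $p$ be the smallest prime divisor of $N$.
\begin{enumerate}
\item The period of $W^\circ$ is not divisible by $p$.
\item If $p$ is not exceptional, then $W$ has a reduction.
\end{enumerate}
\end{prop}

\begin{proof}
The integers $N$ and $p-1$ are coprime, so $2^N$ and $2$ have the same multiplicative order modulo $p$. In particular, $p$ does not divide $2^N-1$.

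For every $i$, the operator $a_i^N$ fixes $W$ pointwise and conjugates $a_{i+1}$ to $a_{i+1}^{2^N}$. By Lemma \ref{lem:order}, applied with $M=V$, the period of $W^\circ$ divides $2^N-1$. This proves the first statement.

Assume now that $p$ is not exceptional. The period $N$ is the least common multiple of the orders of the generators $a_j$ on the finite-dimensional spaces $k[a_j]W$. Hence there is $i$ such that the order of $b:=a_{i+1}$ on $M:=k[b]W$ is divisible by $p$. Since $p$ is not the characteristic of $k$, the operator $b$ has an eigenvalue $\lambda$ on $M$ whose order is divisible by $p$. Choose a non-zero linear form $\mu$ on $M$ with $\mu\circ b=\lambda\mu$. It does not vanish on $W$, because $M=k[b]W$. So $W':=W\cap\ker\mu$ is a hyperplane of $W$.

Let $A:=a_i^N$. This operator fixes $W$ pointwise, and it preserves $M$ because $AM=k[b^{2^N}]W$. For $0\leq j\leq d$, set
$$\mu_j:=\mu\circ A^j,\qquad\lambda_j:=\lambda^{2^{Nj}} .$$
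Then $\mu_j\circ b=\lambda_j\mu_j$, and all the forms $\mu_j$ agree with $\mu$ on $W$. Consequently, they all vanish on $W'[b,2^L]$.

The order of $2^N$ modulo $p$ is larger than $d$, and $p$ divides the order of $\lambda$, so the scalars $\lambda_0,\ldots,\lambda_d$ are distinct. Choose $v\in W$ with $\mu(v)=1$. The Vandermonde matrix
$$\big(\mu_j(b^lv)\big)_{0\leq j,l\leq d}=\big(\lambda_j^l\big)_{0\leq j,l\leq d}$$
is invertible. Hence the vectors $v,bv,\ldots,b^dv$ are linearly independent modulo $W'[b,2^L]$. They belong to $W[b,2^L]$ by \eqref{eq:L}. Thus $\dim W[b,2^L]-\dim W'[b,2^L]\geq d+1$, and $W'$ is a reduction of $W$.
\end{proof}

\subsection{The linear isoperimetric inequality}

\begin{proof}[Proof of Theorem A]
Starting from $W$, we build a finite decreasing sequence of subspaces, in which each term is either a reduction or the interior of the previous one.

We first pass to reductions until we reach a torsion subspace, using Proposition \ref{prop:torsion}. We then take the interior, which has an odd period by Proposition \ref{prop:periodic}. From then on, as long as the period is larger than $1$, we consider its smallest prime divisor $p$ and apply Proposition \ref{prop:prime}. If $p$ is exceptional, we pass to the interior. Otherwise, we pass to a reduction.

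Each period divides the previous one. So once we have taken the interior for an exceptional prime $p$, no later period is divisible by $p$. The number of interiors taken is therefore at most
$$s:=2+\#\{p\text{ prime}\mid p\text{ divides }(2-1)(2^2-1)\cdots(2^d-1)\},$$
a bound that depends only on $d$. Reductions decrease the dimension, so the process ends. Its last term $W_\infty$ has period $1$, that is, $W_\infty\subset W^{H_d}$.

Define $c_0:=1$ and $c_{j+1}:=(d+1)c_j+1$. We claim that if $U$ is a term of the sequence after which at most $j$ interiors are taken, then
$$\dim U-\dim W_\infty\leq c_j\,\delta(U).$$
We argue by induction from the end of the sequence, the case of the last term being clear. If the term following $U$ is a reduction of codimension $c$, then Lemma \ref{lem:reduction} gives
$$\dim U-\dim W_\infty\leq c+c_j(\delta(U)-c)\leq c_j\,\delta(U).$$
If it is the interior of $U$, then Lemma \ref{lem:interior} gives
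$$\dim U-\dim W_\infty\leq\delta(U)+c_{j-1}(d+1)\,\delta(U)=c_j\,\delta(U).$$
This proves the claim. Since $\partial_{a_i}W\leq\partial W$ for every $i$, we conclude from \eqref{eq:defect} that
$$\dim W-\dim W^{H_d}\leq c_s\,\delta(W)\leq c_s\,d\,(2^L-1)\,\partial W .$$

For $d=4$, the primes counted in the definition of $s$ are $3$, $5$ and $7$. Thus $s=5$ and $c_s=3906$, and the constant is $3906\cdot4\cdot31<10^6$.
\end{proof}

\section{Actions of Higman's group}\label{sec:actions}

This last section is devoted to Theorems B and C and to Corollary D.

\subsection{Actions on sets}

\begin{proof}[Proof of Theorem B]
Let $V$ be the $\bbQ$-vector space with basis $\Omega$, and let $W$ be the span of $\Phi$. Then $\partial W=|\bigcup_ia_i\Phi\setminus\Phi|$, and $\dim W^{H_d}$ is the number of orbits contained in $\Phi$. Applying Theorem A to the span of a finite orbit shows that such an orbit is a single point. Hence $\dim W^{H_d}=|\Phi\cap\Omega_0|$, and the inequality is that of Theorem A.

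If an invariant mean gave positive mass to $\Omega\setminus\Omega_0$, this set would carry an invariant mean. By F{\o}lner's criterion for actions \cite{Rosenblatt}, it would contain non-empty finite sets $\Phi$ with $\sum_i|a_i\Phi\setminus\Phi|/|\Phi|$ arbitrarily small, contradicting the inequality. Finally, the action of $H_d$ by translations on a non-trivial amenable quotient would have an invariant mean and no fixed point.
\end{proof}

\subsection{Birational actions}

We use the Lang--Weil estimates \cite{LangWeil} in the following form. Let $B$ be a non-zero finitely generated commutative $\bbF_p$-algebra of Krull dimension $e$. Then $|\Hom(B,\bbF_q)|=O(q^e)$ as $q$ runs over the powers of $p$, and $|\Hom(B,\bbF_q)|\geq q^e/2$ for infinitely many such $q$.

\begin{lem}\label{lem:points}
Let $R$ be a finitely generated integral domain, let $h\in R$ be non-zero, and let $\varepsilon>0$. Then there is a finite field $\bbF_q$ such that
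$$\big|\{\varphi\in\Hom(R,\bbF_q)\mid\varphi(h)=0\}\big|<\varepsilon\,|\Hom(R,\bbF_q)| .$$
\end{lem}

\begin{proof}
We first find a prime $p$ such that $B:=R/pR$ is non-zero and $h$ is not a zero divisor in $B$. If $R$ has positive characteristic, we take this characteristic. Otherwise, by generic freeness, there is an integer $n\geq 1$ such that $R':=R[1/n]$ and $R'/hR'$ are free $\bbZ[1/n]$-modules. Let $p$ be a prime not dividing $n$, so that $B=R'/pR'\neq0$. If $hx=py$ in $R'$, then $y\in hR'$ because $R'/hR'$ has no $p$-torsion, and hence $x\in pR'$. So $h$ is not a zero divisor in $B$.

The element $h$ then lies in no minimal prime of $B$. Thus $B/hB$ is zero or has smaller dimension than $B$, and the Lang--Weil estimates give the result.
\end{proof}

\begin{proof}[Proof of Theorem C]
A morphism $H_d\to\Bir(Y)$ gives an action of $H_d$ on the function field $k(Y)=k(x_1,\ldots,x_n)$ by automorphisms fixing the ground field $k$. Suppose that this action is non-trivial. Write the elements $a_i^{\pm1}(x_j)$ as rational expressions in $x_1,\ldots,x_n$. The subfield $K$ generated by the $x_j$ and by the coefficients of these expressions is finitely generated and $H_d$-invariant, and the action on $K$ is non-trivial. Let $R$ be a finitely generated subring of $K$ whose field of fractions is $K$.

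Let $\bbF_q$ be a finite field, to be chosen later. Let $\Omega$ be the set of pairs $(B,\varphi)$, where $B$ is a subring of $K$ and $\varphi:B\to\bbF_q$ is a ring morphism. The formula
$$g\cdot(B,\varphi):=(gB,\varphi\circ g^{-1})$$
defines an action of $H_d$ on $\Omega$. Each $\varphi\in\Hom(R,\bbF_q)$ extends to the localisation $R_{\ker\varphi}$, and so defines a point $\widehat\varphi:=(R_{\ker\varphi},\varphi)$ of $\Omega$. These points are pairwise distinct. Let $\Phi$ be the finite set that they form.

We first bound the boundary of $\Phi$. The rings $R$ and $a_i^{-1}R$ are finitely generated and have the same field of fractions. Hence there are non-zero elements $u_i\in R$ and $u_i'\in a_i^{-1}R$ with $R[1/u_i]=(a_i^{-1}R)[1/u_i']$. If $\varphi(u_i)\neq0$, then $R_{\ker\varphi}$ is a localisation of this common ring. It is therefore also the localisation of $a_i^{-1}R$ at the kernel of the restriction of $\varphi$. This means that $a_i\cdot\widehat\varphi=\widehat\psi$, where $\psi$ is the restriction of $\varphi\circ a_i^{-1}$ to $R$. So $a_i\cdot\widehat\varphi\in\Phi$.

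Next we bound the number of fixed points. Choose $j$ and $y\in R$ with $a_j^{-1}y\neq y$, and write $a_j^{-1}y-y=v/w$ with $v,w\in R$ non-zero. If $\varphi(vw)\neq0$, then $\varphi(a_j^{-1}y)\neq\varphi(y)$, so $\widehat\varphi$ is not fixed by $a_j$.

Set $h:=vw\prod_iu_i$, an element that does not depend on $q$, and let $Z:=\{\widehat\varphi\in\Phi\mid\varphi(h)=0\}$. The points of $\Phi\setminus Z$ are not global fixed points, and every generator sends them into $\Phi$. Theorem B now gives
$$|\Phi|-|Z|\leq C_d\,d\,|Z| .$$
For a suitable $q$, this contradicts Lemma \ref{lem:points}.
\end{proof}

\subsection{Hyperfinite relations and amenable algebras}

\begin{proof}[Proof of Corollary D]
Let $\mathcal R$ be a hyperfinite equivalence relation on a standard probability space $(X,\nu)$, preserving $\nu$. After discarding a null set, $\mathcal R$ is the increasing union of Borel equivalence relations $\mathcal R_n$ with finite classes, and a morphism from $H_d$ to the full group of $\mathcal R$ is a Borel action whose orbits lie in $\mathcal R$-classes. Let $X_0$ be its set of global fixed points. By Theorem B, every $\mathcal R_n$-class $\Phi$ satisfies
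$$|\Phi\setminus X_0|\leq C_d\sum_i|\{x\in\Phi\mid a_ix\notin\Phi\}| .$$
We divide by $|\Phi|$ and integrate. As $\mathcal R_n$ preserves $\nu$, we get
$$\nu(X\setminus X_0)\leq C_d\sum_i\nu\{x\in X\mid(x,a_ix)\notin\mathcal R_n\} .$$
The right-hand side tends to $0$, so the action is trivial almost everywhere.

Now let $H_d\to\GL_n(A)$ be a morphism, and let $H_d$ act on the space $V=A^n$ of column vectors. Suppose that the image of some $a_i$ is not the identity. Then some column $c$ of the matrix $a_i-1$ is non-zero. Let $S$ be the set of entries of the images of the generators, and let $\varepsilon>0$. Choose a non-zero finite-dimensional subspace $F\subset A$ with $\dim(F+\sum_{s\in S}sF)\leq(1+\varepsilon)\dim F$. If $A$ is the group algebra of an amenable group, we take for $F$ the span of a F{\o}lner set $\Phi$.

The subspace $W:=F^n$ satisfies $\partial W\leq n\varepsilon\dim F$. The map $a_i-1$ vanishes on $W^{H_d}$, and the image of $W$ contains $cF$. Hence Theorem A gives
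$$\dim cF\leq\dim W-\dim W^{H_d}\leq C_d\,n\,\varepsilon\dim F .$$
If $A$ has no zero divisors, then $\dim cF=\dim F$. If $A$ is a group algebra, let $E$ be the union of the supports of the entries of $c$. A translate $Eg$ meets $Eg'$ for at most $|E|^2$ elements $g'$. So there are at least $|\Phi|/|E|^2$ elements $g\in\Phi$ such that the sets $Eg$ are pairwise disjoint, and $\dim cF\geq\dim F/|E|^2$. In both cases we reach a contradiction when $\varepsilon$ is small.
\end{proof}

\end{document}
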